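# Necklaces and the Spectral Determinant of Local $\mathbb P^1\times\mathbb P^1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the operator $e^{\mathsf p}+e^{-\mathsf p}+e^{\mathsf x}+me^{-\mathsf x}$, the quantized mirror curve of local $\mathbb P^1\times\mathbb P^1$. Grassi, Hatsuda and Mariño conjectured an exact formula for its spectral determinant in terms of topological string free energies. The main result of the paper is a proof of this formula for every $\hbar>0$ and every mass $m>0$, with an explicit normalizing constant.

The proof rests on two expansions of Cauchy determinants into necklaces. One gives a bilinear equation for the spectral determinant. The other identifies the Nekrasov–Shatashvili free energy.

As an application we obtain the Airy formula for the partition function of the ABJM matrix model.

## Introduction

Let $[\mathsf x,\mathsf p]=i\hbar$ and $m=e^\xi$. Consider
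$$O_\xi=e^{\mathsf p}+e^{-\mathsf p}+e^{\mathsf x}+me^{-\mathsf x},\qquad \Xi(\kappa,\xi)=\det(1+\kappa O_\xi^{-1}).$$
Here $O_\xi$ is the Friedrichs extension from the span of Gaussians. Its inverse is of trace class [KMZ], [LST].

For $|\kappa|>2+2|m|^{1/2}$, let $Y$ be the continued fraction solving $Y(p)+m/Y(p-i\hbar)=\kappa+2\cosh p$. The *quantum mirror map* is
$$\delta(\kappa)=\frac1{2\pi i}\int_{-i\pi}^{i\pi}\log Y(p)\,dp=\log\kappa-\frac{1+m}{\kappa^2}+\dots$$
It depends on $\xi$ only through $m$, and $\delta(-\kappa)\equiv\delta(\kappa)+i\pi \pmod{2\pi i}$.

Put $t=(t_1,t_2)=(2\delta,2\delta-\xi)$. Let $F^{\rm top}$ and $F^{\rm NS}$ be the instanton parts of the topological string and Nekrasov–Shatashvili free energies; they are defined in Section 2. Set
$$J=J_{\rm pol}+\frac{t\cdot\partial_t+\hbar\partial_\hbar-1}{2\pi}F^{\rm NS}(t,\hbar)+F^{\rm top}\Big(\frac{2\pi t}\hbar,\frac{4\pi^2}\hbar\Big),\tag{0.1}$$
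$$J_{\rm pol}=\frac{2\delta^3}{3\pi\hbar}-\frac{\xi\delta^2}{2\pi\hbar}+\Big(\frac\pi{3\hbar}-\frac\hbar{12\pi}\Big)\delta .$$
The conjecture of [GHM1], known as the topological string/spectral theory correspondence, asserts in this case that
$$\Xi(\kappa,\xi)=e^{A(\xi)}\,\Theta(\kappa,\xi),\qquad \Theta(\kappa,\xi)=\sum_{n\in\mathbb Z}e^{J(\delta(\kappa)+2\pi in,\ \xi)},\tag{0.2}$$
with $A$ independent of $\kappa$. Our main result, Theorem 4.4, is that (0.2) holds with
$$A(\xi)=-\frac{\pi\xi}{8\hbar}+\frac18\int_{\mathbb R+i0}\Big(\frac{e^{-iu\xi}}{\sinh\hbar u}-2\cosh\pi u\,\coth\frac{\hbar u}2\Big)\frac{du}{u\sinh^2\pi u}.\tag{0.3}$$

The conjecture grew out of work on the ABJM matrix model [MP], [HMMO], and it has passed many numerical tests. The Weyl law was proved in [LST]. A degenerate form, the four-dimensional limit with $\hbar\to\infty$, was established in [BGT1] and extended to higher rank in [GGH]. Some arithmetic consequences were proved in [DKS]. Bilinear equations for $\Xi$ were conjectured in [GHM2], [BGT2], and were used in [KNP] to reconstruct the large $N$ expansion of the ABJM model. To our knowledge, the full formula has not been proved for any geometry at finite $\hbar$.

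Our tool, Fredholm's formula for minors, has an analogue in Borodin's work on the matrix Whittaker kernel [B, Proposition 1.1]. There a sum of integrated determinants is expanded into necklaces with marked and mute beads. Summing over the mute beads leaves a determinant in the marked ones. We apply Fredholm's formula to the Cauchy kernel $1/(z+z')$ and place the marked beads on the imaginary axis, where they change the mass. This shows that $\Xi$ satisfies a $q$-Painlevé equation.

Both sides of (0.2) then solve one difference equation in $\xi$. It remains to match the integer powers of $m$ as $m\to0$. We do this for small $\hbar$ and continue analytically in $\hbar$.

The paper is organized as follows. In Section 1 we prove the bilinear equation for $\Xi$. Section 2 deals with the right-hand side of (0.2), including its convergence. In Section 3 we compute the expansion of $\Xi$ for small $\hbar$. The main theorem is proved in Section 4, and Section 5 applies it to the ABJM model.

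## 1. Bilinear equation

Set $c(y)=2\cosh(y/2)$ and
$$\log\omega(y)=-\int_{\mathbb R}\frac{\log c(y-x)\,dx}{2\hbar\cosh(\pi x/\hbar)},\qquad V_\xi(y)=e^{-\xi/4}\,\omega\big(y+\tfrac\xi2\big)\,\omega\big(y-\tfrac\xi2\big).$$
Shifting the contour, we see that $\omega$ is holomorphic and zero-free for $|\operatorname{Im}y|<\pi+\hbar/2$. Moreover, $\log\omega(y)\pm y/4$ decays exponentially as $\operatorname{Re}y\to\pm\infty$. Since $\log c(y+i\pi)-\log c(y-i\pi)=i\pi\operatorname{sgn}y$, we have
$$\omega(y+i\pi)=i\,\frac{i+z}{i-z}\,\omega(y-i\pi),\qquad z=e^{\pi y/\hbar}.\tag{1.1}$$
Let $\mathsf k$ be convolution with $1/(4\hbar\cosh(\pi y/2\hbar))$. Its Fourier multiplier is $1/(2\cosh\hbar u)$.

**Proposition 1.1** ([KMZ]). *The operator $O_\xi^{-1}$ is unitarily equivalent to $V_\xi^{1/2}\mathsf kV_\xi^{1/2}$.*

*Proof.* Use the canonical pair $\mathsf x-\mathsf p$, $(\mathsf x+\mathsf p)/2$. After real translations, the quadratic form of $O_\xi$ is
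$$e^{\xi/4}\int\Big(c(y+\tfrac\xi2)|\psi(y-\tfrac{i\hbar}2)|^2+c(y-\tfrac\xi2)|\psi(y+\tfrac{i\hbar}2)|^2\Big)dy .$$
Let $F$ be the outer function in the strip with $|F(y\mp i\hbar/2)|^2=1/c(y\pm\xi/2)$. The Poisson formula gives $|F|^2=e^{\xi/4}V_\xi$ on $\mathbb R$.

The substitution $\psi=F\phi$ turns the form into $e^{\xi/4}\langle\phi,\mathsf k^{-1}\phi\rangle$. The functions $F^{\pm1}$ grow at most exponentially in a slightly wider strip. Hence the substitution identifies the closures of the two forms, and $O_\xi^{-1}=e^{-\xi/4}F\mathsf k\bar F$. ∎

For a complex measure $\nu$ on $\mathbb R_+$ with $\int|\nu|/z<\infty$, put
$$D[\nu]=\sum_{n\ge0}\frac1{n!}\int\det\Big[\frac1{z_i+z_j}\Big]_{i,j=1}^n\prod_j\nu(dz_j).$$
The determinant is at most $\prod(2z_j)^{-1}$. In the variable $z=e^{\pi y/\hbar}$ we have $\Xi=D[\frac\kappa{2\pi}V_\xi\,dz]$. This extends $\Xi$ holomorphically to $|\operatorname{Im}\xi|<2\pi+\hbar$, and also to $\hbar$ near the positive axis. Note that
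$$\Xi(\kappa,\xi)=\Xi(\kappa e^{-\xi/2},-\xi).\tag{1.2}$$

**Lemma 1.2.** *Let $a,b\in i\mathbb R_{>0}$ and $\beta_a(z)=(a+z)/(a-z)$. Then*
$$(a+b)\,D[\beta_a\nu]\,D[-\beta_b\nu]=a\,D[\nu]\,D[-\beta_a\beta_b\nu]+b\,D[-\nu]\,D[\beta_a\beta_b\nu].$$

*Proof.* Take $a_i,b_i\in i\mathbb R_{>0}$. Border each Cauchy matrix in $D[\nu]$ by $k$ rows with arguments $-a_i$ and $k$ columns with arguments $-b_j$. Call the resulting series $D_k$.

Expand the determinants into necklaces, regarding the border as marked and the $z_j$ as mute. The necklaces without marked beads sum to $D[\nu]$. The others break into strings of mute beads, each joining a marked row to a marked column. These strings sum to
$$K(a,b)=-\frac1{a+b}-\int\frac{\nu(dz)}{(z-a)(z-b)}+\cdots .$$
Therefore $D_k=D[\nu]\det[K(a_i,b_j)]$. This is the one-colour case of the argument in [B], that is, Fredholm's formula for minors. It holds for small $\nu$. The resulting identity $D[\nu]D_2=\det[D_1(a_i,b_j)]$ then holds for all $\nu$ by analyticity.

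By Cauchy's formula,
$$D_k=(-1)^k\det\Big[\frac1{a_i+b_j}\Big]\,D\Big[\prod_i\beta_{a_i}\beta_{b_i}\,\nu\Big].$$
Set $a_1=a$, $b_1=b$, multiply the identity by $b_2$, and let $a_2\to0$, $b_2\to i\infty$. Since $|\beta_a|=1$, $\beta_0=-1$ and $\beta_\infty=1$, the claim follows. ∎

Identities of this type are classical in soliton theory. We write $\tilde m=e^{2\pi\xi/\hbar}$.

**Proposition 1.3.** *For real $\xi$,*
$$(1+\tilde m^{1/2})\,\Xi(\kappa,\xi+2\pi i)\,\Xi(\kappa,\xi-2\pi i)=\Xi(\kappa,\xi)^2+\tilde m^{1/2}\,\Xi(-\kappa,\xi)^2.\tag{1.3}$$

*Proof.* Take $\nu=\frac\kappa{2\pi}V_\xi(y-i\pi)\,dz$, $a=i\tilde m^{-1/4}$ and $b=i\tilde m^{1/4}$. By (1.1),
$$\beta_aV_\xi(y-i\pi)=V_{\xi+2\pi i}(y),\quad -\beta_bV_\xi(y-i\pi)=V_{\xi-2\pi i}(y),\quad -\beta_a\beta_bV_\xi(y-i\pi)=V_\xi(y+i\pi).$$
The kernel of $\mathsf k$ depends only on $y-y'$. So we may shift all contours together and replace $V_\xi(y\pm i\pi)$ by $V_\xi(y)$. Now apply Lemma 1.2. ∎

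For $\kappa\in i\mathbb R$, define $\delta_0$ by $2\cosh\delta_0=\kappa$, $\operatorname{Re}\delta_0\ge0$, $\operatorname{Im}\delta_0=\pm\pi/2$.

**Proposition 1.4.** *Let $\kappa\in i\mathbb R$ and $\hbar_0>0$. For some $\varepsilon>0$, the function*
$$\Xi(\kappa,\xi)\exp\frac{\xi(\delta_0^2+\pi^2/4)}{2\pi\hbar}$$
*is bounded for $\operatorname{Re}\xi\le-1$, $|\operatorname{Im}\xi|\le2\pi+\varepsilon$ and $|\hbar-\hbar_0|\le\varepsilon$.*

*Proof.* Let $\chi$ be the indicator of $|y|\le|\operatorname{Re}\xi|/2$. Put $f=\log(1+\kappa\mathsf k)$ and $\Gamma=\chi f\chi$. The function $V_\xi-\chi$ decays exponentially away from the two ends of the interval. The kernels of $\mathsf k$ and $f$ are smooth and decay exponentially.

Hence $(V_\xi-\chi)\mathsf k$, $\chi\mathsf k(1-\chi)$ and $\chi f(1-\chi)$ have bounded trace norms. Also
$$\|\Gamma^n-\chi f^n\chi\|_1\le n\|f\|^{n-1}\|\chi f(1-\chi)\|_1 .$$
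It follows that $\|1+\kappa V_\xi\mathsf k-e^\Gamma\|_1\le C$, and so $|\Xi|\le C'|e^{\operatorname{Tr}\Gamma}|$. Finally,
$$\operatorname{Tr}\Gamma=\frac{|\operatorname{Re}\xi|}{2\pi}\int\log\Big(1+\frac\kappa{2\cosh\hbar u}\Big)du=|\operatorname{Re}\xi|\,\frac{\delta_0^2+\pi^2/4}{2\pi\hbar}.\qquad∎$$

## 2. The free energies

Write $\operatorname{sh}x=2\sinh(x/2)$, $\epsilon_+=\epsilon_1+\epsilon_2$, $Q_i=e^{-t_i}$ and $(\delta_1,\delta_2)=(\delta,-\delta)$. The Nekrasov function is the following sum over pairs of Young diagrams:
$$Z=\sum_{\lambda_1,\lambda_2}m^{|\lambda_1|+|\lambda_2|}\prod_{\alpha,\beta=1}^2\ \prod_{s\in\lambda_\alpha}\frac1{\operatorname{sh}E_{\alpha\beta}(s)\,\operatorname{sh}(\epsilon_+-E_{\alpha\beta}(s))},$$
$$E_{\alpha\beta}(s)=\delta_\beta-\delta_\alpha-\epsilon_1\operatorname{leg}_{\lambda_\beta}(s)+\epsilon_2(\operatorname{arm}_{\lambda_\alpha}(s)+1).$$
Set
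$$\mathcal F(\epsilon_1,\epsilon_2;t)=\log Z-\sum_{k\ge1}\frac{2\cosh(k\epsilon_+/2)}{k\operatorname{sh}(k\epsilon_1)\operatorname{sh}(k\epsilon_2)}Q_1^k .$$
This is a power series in $Q_1,Q_2$, even in $(\epsilon_1,\epsilon_2)$. By definition,
$$F^{\rm top}(t,\hbar)=\mathcal F(i\hbar,-i\hbar;t),\qquad F^{\rm NS}(t,\hbar)=i\lim_{\epsilon_2\to0}\epsilon_2\,\mathcal F(i\hbar,\epsilon_2;t).$$
The coefficient of $Q_1+Q_2$ is $-1/(2\sin^2\frac\hbar2)$ in the first series and $-\cot\frac\hbar2$ in the second. A subscript $d=(d_1,d_2)$ denotes the coefficient of $Q_1^{d_1}Q_2^{d_2}$, and $|d|=d_1+d_2$.

We shall use five known facts about these formal series.

**(F1)** The series $\mathcal F$ is symmetric in $t_1,t_2$. It is the refined vertex free energy of local $\mathbb P^1\times\mathbb P^1$ [IKV], which does not depend on the preferred direction [NO], [Ar].

**(F2)** (Gopakumar–Vafa property [Pe], [Ko].) There are integers $n_d$ such that
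$$F^{\rm top}_d=\sum_{k|d}\frac{n_{d/k}}{4k\sin^2(k\hbar/2)}+f_d(\hbar),$$
where $f_d$ is a Laurent polynomial in $q=e^{i\hbar}$.

**(F3)** (Blowup equations [NY, Theorem 2.4].) For $j=0,\pm1$, with $v=(2n,2n-j)$,
$$\sum_{n\in\mathbb Z}(-1)^ne^{\epsilon_+(jn^2-\frac{4n^3-n}3)}Q_1^{n^2-jn}Q_2^{n^2}\,e^{\mathcal F(\epsilon_1,\epsilon_2-\epsilon_1;\,t+\epsilon_1v)+\mathcal F(\epsilon_1-\epsilon_2,\epsilon_2;\,t+\epsilon_2v)}=e^{\mathcal F(\epsilon_1,\epsilon_2;t)} .$$

**(F4)** ($q$-Painlevé III relations [BS], [MN].) For $\sigma,j\in\{0,1\}$, with $v=(l,l-j)$, put
$$S^\sigma_j=\sum_{l\equiv\sigma\ (2)}(Q_1Q_2)^{l^2/2}Q_1^{-lj}\,e^{F^{\rm top}(t+i\hbar v,\hbar)+F^{\rm top}(t-i\hbar v,\hbar)} .$$
Then $S_1^\sigma=S_0^\sigma+(Q_2/Q_1)^{1/2}S_0^{1-\sigma}$.

**(F5)** (Integral formula, see [FM].) Let $\epsilon_1,\epsilon_2>0$, $\delta\in i\mathbb R$ and $w_0(p)=2\cosh p+2\cosh\delta$. Integrating over $[-i\pi,i\pi]$,
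$$Z=\sum_n\frac1{n!}\int\det\Big[\frac1{\operatorname{sh}(p_i-p_j+\epsilon_2)}\Big]\prod_{i,j}\frac{\operatorname{sh}(p_i-p_j+\epsilon_+)}{\operatorname{sh}(p_i-p_j+\epsilon_1)}\prod_j\frac{m\,dp_j/2\pi i}{w_0(p_j+\frac{\epsilon_+}2)\,w_0(p_j-\frac{\epsilon_+}2)} .$$

Let us introduce some notation. Put $f^\pm(p)=f(p\pm\epsilon/2)$, $\bar f(p)=f(-p)$ and $r=m/(w_0^+w_0^-)$. Let $\langle f\rangle$ be the sum of the residues of $f$ at the points $i\pi\pm\delta-(k-\frac12)\epsilon$, $k\ge1$. Define formal series in $m$ recursively by
$$X=re^\eta,\quad \eta=\varphi^{++}+\bar\varphi^{--},\quad P=\log(1+X),\quad \varphi(p)=\Big\langle P(\cdot)\,\tfrac12\coth\frac{p-\cdot}2\Big\rangle .\tag{2.1}$$
Their coefficients are rational in $e^p$. Those of $P$ are even and vanish at $\operatorname{Re}p=\pm\infty$. By partial fractions, $P=\varphi+\bar\varphi$ and $\varphi(\pm\infty)=\pm\frac12\langle P\rangle$.

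**Proposition 2.1.** *The limit $W=\lim_{\epsilon_2\to0}\epsilon_2\log Z|_{\epsilon_1=\epsilon}$ exists, and*
$$W=-\big\langle\operatorname{Li}_2(-X)+\tfrac12P\eta\big\rangle,\qquad dW=\langle P\,d\log r\rangle+\tfrac12\big\langle P(\varphi'^{++}-\bar\varphi'^{--})\big\rangle\,d\epsilon,$$
*where $d$ acts on $\delta,\xi,\epsilon$.*

This description is due to Nekrasov and Shatashvili [NS]. The proof follows the cluster expansions of [MY], [BSV].

*Proof.* Expand the determinant in (F5) into necklaces. We have $1/\operatorname{sh}(x+\epsilon_2)=\sum_{n\ge0}e^{-(n+1/2)(x+\epsilon_2)}$. So, against a smooth function, a necklace of length $\ell$ acts as $(-1)^{\ell-1}/(\ell\epsilon_2)$ times the integral over the diagonal, up to $O(1)$. Including the symmetry factor $1/\ell$, the necklaces have generating function $-\operatorname{Li}_2(-x)/\epsilon_2$.

Each pair of beads carries a factor $1+\epsilon_2G(p_i-p_j)+O(\epsilon_2^2)$, where
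$$G(x)=\tfrac12\coth\tfrac{\epsilon+x}2+\tfrac12\coth\tfrac{\epsilon-x}2 .$$
Expand these factors into links. Then $\log Z$ is the sum over connected diagrams. Those of order $1/\epsilon_2$ are trees of necklaces, and the rest are $O(1)$.

Trees rooted at a bead sum to $P=\log(1+X)$ with $X=re^{G*P}$. Closing the contour to the left gives $G*P=\eta$, which is (2.1).

A tree has one more necklace than links, and this gives the formula for $W$. Marking a bead or a link gives the formula for $dW$. All coefficients are rational in $e^\delta$ and $e^\epsilon$, so the identities extend to generic complex values. ∎

Call $\hbar$ *generic* if $\hbar/2\pi$ is irrational and is not a Liouville number. The separate terms of (0.1) have poles at rational $\hbar/2\pi$, and the conjecture includes the claim that these poles cancel [HMMO].

**Proposition 2.2.** *There is a locally bounded function $T(\hbar)$ with the following properties in the region $\operatorname{Re}t_1,\operatorname{Re}t_2\ge T(\hbar)$. For generic $\hbar$, the series in (0.1) converge absolutely. The function $J$ extends continuously to all $\hbar>0$ and is holomorphic in $t$. Locally uniformly in $\hbar$, for some $c>0$,*
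$$|J-J_{\rm pol}|\le C(1+|\operatorname{Im}t|)^2\,e^{-c\min_i\operatorname{Re}t_i}.\tag{2.2}$$

*Proof.* We first pass to the limit $\epsilon_1=i\hbar$, $\epsilon_2\to0$ in (F3), as in [GG]. For $v\in\mathbb Z^2$ put
$$U_v=F^{\rm top}(t+i\hbar v)+\partial_\hbar F^{\rm NS}-i\,v\cdot\partial_tF^{\rm NS}.$$
The limit reads
$$e^{U_{(0,-j)}}=1-\sum_{n\ne0}u_{n,j}\,Q_1^{n^2-jn}Q_2^{n^2}\,e^{U_{(2n,2n-j)}},\qquad|u_{n,j}|=1 .\tag{2.3}$$

Let $M_d$ be the supremum of $|(U_v)_d|$ over real $\hbar$ and over $v\in\{0,\pm e_1,\pm e_2\}$. Since $(U_{e_i}+U_{-e_i}-2U_0)_d=-|1-q^{d_i}|^2F^{\rm top}_d$, we have
$$|1-q^{d_i}|\,|1-q^{d_{i'}}|\,|F_d^{\rm top}|\le4M_d\qquad(i,i'=1,2).\tag{2.4}$$
Write $v$ as a sum of $L$ vectors $e=\pm e_i$. The difference $(U_v-U_0)_d-\sum_e(U_e-U_0)_d$ is a sum of $\binom L2$ terms, each bounded by (2.4). Hence $|(U_v)_d|\le(1+2L^2)M_d$.

In (2.3), the monomial with index $n$ has degree at least $n^2$, and $L\le5|n|$. By (2.3) and (F1), the series $M(x)=\sum M_dx^{|d|}$ is majorized coefficientwise by
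$$-5\log\Big(1-\frac{2xe^{51M}}{1-xe^{51M}}\Big).$$
Induction on the degree and the implicit function theorem give $M_d\le C^{|d|}$.

Next, (2.4) at $q=1$ and Möbius inversion give $|n_d|\le C^{|d|}$. So $(1-q^{d_i})^2f_d$ obeys a bound of the same form when $d_i\neq0$. The formula for $Z$ shows that $f_d$ has degree $O(|d|^2)$. Bernstein's inequality then gives $|f_d|\le C^{|d|}$.

Write
$$F^{\rm NS}_d=\sum_{k|d}n_{d/k}\frac{\cot(k\hbar/2)}{2k^2}+h_d(\hbar).$$
Then $h_d'=(U_0)_d-f_d$, and $h_d$ is odd and $2\pi$-periodic. Thus $|h_d|+|h_d'|\le C^{|d|}$. This proves convergence for generic $\hbar$.

Finally, set
$$I(x)=-\frac18\int_{\mathcal H}\frac{e^{iux}\coth(\hbar u/2)}{u\sinh^2\pi u}\,du,$$
where $\mathcal H$ is a counterclockwise hairpin around the poles on the positive imaginary axis. Taking residues gives, for generic $\hbar$,
$$J-J_{\rm pol}=\sum_d\Big[n_dI(d\cdot t)+\frac{t\cdot\partial_t+\hbar\partial_\hbar-1}{2\pi}\,h_d(\hbar)e^{-d\cdot t}+f_d\Big(\frac{4\pi^2}\hbar\Big)e^{-2\pi d\cdot t/\hbar}\Big].$$
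A hairpin of width $1/(1+|\operatorname{Im}x|)$ gives $|I(x)|\le C(1+|\operatorname{Im}x|)^2e^{-c\operatorname{Re}x}$. Hence this series converges locally uniformly for all $\hbar>0$, and it satisfies (2.2). ∎

Since $\operatorname{Re}J_{\rm pol}(\delta+2\pi in,\xi)=-\frac{2\pi}\hbar n^2\operatorname{Re}(t_1+t_2)+O(|n|)$, the series $\Theta$ converges and is continuous in $\hbar$.

It is convenient to write $J=J_0+J_1+J_2$, where
$$J_0=J_{\rm pol}-2I(2\delta),\qquad J_1=\frac{\delta\partial_\delta+\xi\partial_\xi+\hbar\partial_\hbar-1}{2\pi}\,\big(iW|_{\epsilon=i\hbar}\big),$$
and $J_2$ is the power series in $\tilde m$ coming from $\log Z$. For $|\operatorname{Im}\delta|<\pi$ we have
$$J_0=-\frac{\xi\delta^2}{2\pi\hbar}+\frac14\int_{\mathbb R+i0}\frac{\cos(2u\delta)\coth(\hbar u/2)}{u\sinh^2\pi u}\,du .\tag{2.5}$$
Indeed, split the cosine into exponentials and substitute $u\to-u$ in one of them. The residue at $u=0$ supplies the remaining terms of $J_{\rm pol}$.

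**Proposition 2.3** (cf. [BGT2]).
$$\Theta(\kappa,\xi+2\pi i)\,\Theta(\kappa,\xi-2\pi i)=\Theta(\kappa,\xi)^2+\tilde m^{1/2}\,\Theta(-\kappa,\xi)^2.\tag{2.6}$$

*Proof.* By continuity we may take $\hbar$ generic. Each term of each product has the form $e^{J(t+2\pi iv)+J(t-2\pi iv)}$. Here $t$ corresponds to a midpoint in $\delta+\pi i\mathbb Z$, and $v=(l,l-j)$, with $j=1$ on the left and $j=0$ on the right.

The $F^{\rm NS}$ part of $J$ is linear in $t$ with $2\pi i$-periodic coefficients. It therefore contributes a factor independent of $v$. The second difference of $J_{\rm pol}$ equals
$$-\tfrac{2\pi}\hbar\big(\tfrac{l^2}2(t_1+t_2)-ljt_1\big).$$
So the terms with a given midpoint cancel by (F4), applied at $(2\pi t/\hbar,4\pi^2/\hbar)$. ∎

## 3. Small Planck constant

A superscript $(N)$ denotes truncation after the $N$th power of $m$, or of $\tilde m$ in the case of $J_2$.

**Proposition 3.1.** *Fix $K$ and $N$, and let $\hbar$ be small enough. For $0\ne\kappa\in i[-K,K]$ and real $\xi\to-\infty$,*
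$$\log\Xi(\kappa,\xi)=J_0(\delta_0,\xi)-J_0(\tfrac{i\pi}2,\xi)+o(1),\tag{3.1}$$
$$\log\Xi(\kappa,\xi)=(J_0+J_1^{(N)})(\delta^{(N)}(\kappa),\xi)+C_N(\xi)+O(m^N),\tag{3.2}$$
*where $C_N$ does not depend on $\kappa$.*

*Proof.* The proof has four steps. Put $\epsilon=i\hbar$, $\Delta f=f^+-f^-$, $\Sigma f=f^++f^-$ and $\lambda=\log w_0$. A dot denotes $\partial_\delta$, and all integrals are over $\mathbb R$.

We let $\delta$ vary near a long segment of the line $\operatorname{Im}\delta=\pi/2$. For small $\hbar$, the poles of the first $N$ coefficients in (2.1) stay away from the real axis.

**Step 1.** We build a formal solution of the difference equation, following the idea of [KT]. Set
$$g=e^{\varphi^++\bar\varphi^-}/w_0,\qquad w=(1+\Sigma X)/g,\qquad Y=w_0e^{\Delta\bar\varphi}.$$
Then (2.1) gives
$$X(1+X)=mg^+g^-,\qquad w=Y+m/Y^{--}.\tag{3.3}$$
The second formula shows that, modulo $2\pi i$, the poles of $w$ lie among the points $i\pi\pm\delta+k\epsilon$, $k\ge0$. Since $w$ is even, only $k=0$ is possible. There $\Sigma X$ has a simple pole, which is cancelled by $w_0$.

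Also $w/w_0\to1$ at infinity. Hence $w=2\cosh p+\kappa(\delta,m)$ for a formal series $\kappa(\delta,m)=2\cosh\delta+O(m)$, even in $\delta$. For $\operatorname{Re}\delta>0$, the mean of $\log Y$ over $[-i\pi,i\pi]$ is $\delta$. So $\kappa(\delta,m)$ is the inverse of the quantum mirror map.

**Step 2.** We now construct an approximate resolvent. Its form is modelled on [FT].

Replace $\varphi$ by $\varphi^{(N)}$ in the definition of $g$. Define $X$ as the small root of the first equation in (3.3), and put $w=(1+\Sigma X)/g$. These are now actual functions, and
$$w=2\cosh p+\kappa^{(N)}(\delta,m)+O(m^{N+1})$$
uniformly on $\mathbb R$. Define an odd function $\theta$ by
$$\theta'(p)=\frac\pi{2i\hbar^2}\int\frac{L(p-x)\,dx}{\cosh^2(\pi x/\hbar)},\qquad L=\log\frac X{1+X}.$$
The Fourier transform shows that $\Delta\theta=L$. Therefore the functions $\psi_{1,2}=g^{1/2}e^{\pm\theta/2}$ satisfy
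$$m^{1/2}\psi_1^+\psi_2^-=X,\qquad m^{1/2}\psi_1^-\psi_2^+=1+X,\qquad m^{1/2}(\psi_j^{++}+\psi_j^{--})=w\psi_j .$$
Consider the kernel
$$\mathcal G(p,p')=\frac{\psi_1(p)\psi_2(p')-\psi_2(p)\psi_1(p')}{2i\hbar\sinh(\pi(p-p')/\hbar)} .$$
Apply $w(p)+m^{1/2}(e^{\mathsf x}+e^{-\mathsf x})$ to it, where $e^{\pm\mathsf x}$ shift $p$ by $\pm(i\hbar-i0)$. The principal value parts cancel. By the Sokhotski formula, the rest is the delta function with coefficient $(1+X)-X=1$.

For $h\in C_c^\infty$, the function $\mathcal Gh$ is analytic in $|\operatorname{Im}p|<\hbar$. It decays there like $e^{-(\pi/\hbar-C)|p|}$, so it belongs to the form domain. Thus $\mathcal G$ is the kernel of the inverse operator.

After a translation of $\mathsf x$, the operator just inverted differs from $O_\xi+\kappa^{(N)}$ by $O(m^{N+1})$ in norm. Proposition 1.1 gives $\|O_\xi^{-1}\|_1=O(|\xi|)$. Since $\mathcal G(p,p)=g\theta'/2\pi i$, the resolvent identity yields
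$$2\pi i\,\frac d{d\delta}\log\Xi(\kappa^{(N)},\xi)=\int\dot\kappa\,g\,\theta'\,dp+O(|\xi|m^{N+1}).\tag{3.4}$$
Within this error we may compute the integral with the formal series of Step 1. For these,
$$\theta=\theta_0+\varphi^+-\bar\varphi^-,\qquad \Delta\theta_0=\log r .$$

**Step 3.** We find a primitive of (3.4) in $\delta$. Let $\gamma=\log g$ and $\tilde P=\varphi-\bar\varphi$. Then
$$\gamma=-\lambda+\tfrac12\Sigma P+\tfrac12\Delta\tilde P,\qquad\theta=\theta_0+\tfrac12\Delta P+\tfrac12\Sigma\tilde P .$$
Differentiating $wg=1+\Sigma X$ and using $X\,\Sigma\dot\gamma=\dot X+X\dot P$, we get
$$\dot\kappa g=\dot\lambda-\tfrac12\Delta\dot{\tilde P}+\tfrac12\Delta(X\Delta\dot\gamma).$$
Since $X\Delta\theta'=P'$, the last term contributes $-\frac12\int P'\Delta\dot\gamma$ to (3.4). The cross terms cancel, and we are left with
$$\int\dot\kappa g\theta'=\int\big(\dot\lambda-\tfrac12\Delta\dot{\tilde P}\big)\big(\theta_0+\tfrac12\Sigma\tilde P\big)'-\tfrac14\int P'\,\Delta\Sigma\dot P .$$
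The form $\int f'\Delta h=\int f'(p)\int_{-\epsilon/2}^{\epsilon/2}h'(p+x)\,dx\,dp$ is symmetric in $f,h$, and so is $\int f'\Delta\Sigma h$. Moreover, $\Sigma\dot\lambda=-\partial_\delta\log r$ and $\bar\varphi(p)=\varphi(-p)$. Hence
$$\int\dot\kappa g\theta'=\int\dot\lambda\theta_0'-\dot{\mathcal S},\qquad\mathcal S=\int\varphi'\log r+\frac12\int\varphi'\,\Delta\Sigma\varphi .\tag{3.5}$$

The Fourier transforms of $\dot\lambda$ and $\lambda$ are
$$\frac{2\pi\sin u\delta}{\sinh\pi u}\qquad\text{and}\qquad-\frac{2\pi\cos u\delta}{u\sinh\pi u},$$
the latter in the sense of the finite part. Also, $\theta_0'/2i+\xi/2\hbar$ is obtained from $\lambda$ by the multiplier $\frac u2\coth\frac{\hbar u}2$. Parseval's formula and (2.5) give $\int\dot\lambda\theta_0'=2\pi i\dot J_0$.

**Step 4.** It remains to show that $\mathcal S=-2\pi iJ_1$, that is,
$$\mathcal S=(\delta\partial_\delta+\xi\partial_\xi+\epsilon\partial_\epsilon-1)W.\tag{3.6}$$
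Put $s=p-i\pi$. Integration by parts gives $\langle\operatorname{Li}_2(-X)\rangle=\langle sP(\log r+\eta)'\rangle$. By Proposition 2.1, the right-hand side of (3.6) is the sum of
$$\mathcal L=\Big\langle P\Big(\xi-\sum_b\frac{s-b}2\coth\frac{s-b}2\Big)\Big\rangle,\qquad b=\pm\delta\pm\frac\epsilon2,$$
and
$$\mathcal Q=\Big\langle P\Big((s+\tfrac\epsilon2)\varphi'^{++}+(s-\tfrac\epsilon2)\bar\varphi'^{--}+\tfrac12\eta\Big)\Big\rangle .$$

We have $\varphi'(x)=\langle P/(4\cosh^2\frac{x-s}2)\rangle$ and $\log r(x)=\xi-\sum_b\log c(x-b)$. The elementary integral
$$\int\frac{\log c(x-b)\,dx}{4\cosh^2\frac{x-s}2}=\frac{s-b}2\coth\frac{s-b}2$$
shows that $\mathcal L=\int\varphi'\log r$.

In $\mathcal Q$, substitute $P=\varphi+\bar\varphi$. The terms quadratic in $\bar\varphi$ have no poles at the relevant points. In the mixed terms containing $\varphi^{++}$, shift $p$ by $-\epsilon$. The mixed terms then add up to the derivative of $(s-\frac\epsilon2)\varphi\bar\varphi^{--}$, which has no residues. Thus
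$$\mathcal Q=\big\langle\varphi\big((s+\tfrac\epsilon2)\varphi'^{++}+\tfrac12\varphi^{++}\big)\big\rangle .$$
This is the sum of all residues in the strip $0<\operatorname{Im}p<2\pi$. Integrating over its boundary and using $\varphi(+\infty)^2=\varphi(-\infty)^2$, we get
$$\mathcal Q=-\int\varphi\,\varphi'^{++}=\frac12\int\varphi'\Delta\Sigma\varphi .$$
This proves (3.6).

Now integrate (3.4) from $\delta=i\pi/2$, where $\kappa^{(N)}=O(m)$ and $\log\Xi=O(|\xi|m)$. Since $\kappa(\delta,m)$, $J_0$ and $J_1$ are even in $\delta$, this covers both halves of the imaginary $\kappa$ axis. We obtain (3.1) and (3.2). ∎

## 4. The spectral determinant

Write $\nabla R(\xi)=R(\xi+2\pi i)+R(\xi-2\pi i)-2R(\xi)$ and
$$\|R\|_\alpha^2=\int_{-\infty}^{\xi_0}|R(\xi)|^2e^{-2\alpha\xi}\,d\xi .$$

**Lemma 4.1.** *Let $R$ be holomorphic and bounded for $\operatorname{Re}\xi\le\xi_0$, $|\operatorname{Im}\xi|\le2\pi$. Suppose that $\|\nabla R\|_\alpha<\infty$ for some $\alpha\notin\mathbb Z$. Then there are numbers $a_j,b_j$ such that*
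$$\Big\|R-\sum_{0\le j<\alpha}(a_j+b_j\xi)e^{j\xi}\Big\|_\alpha<\infty .$$
*They depend holomorphically on parameters if $R$ does and the bounds are locally uniform. If they all vanish and $\alpha\in\mathbb Z+\frac12$, then*
$$\|R\|_\alpha\le C\big(\|\nabla R\|_\alpha+e^{-\alpha\xi_0}\sup|R|\big)$$
*with an absolute constant $C$.*

*Proof.* Let $\hat R(s)=\int_{-\infty}^{\xi_0}Re^{-s\xi}d\xi$ for $\operatorname{Re}s<0$. Shifting contours gives
$$-4\sin^2(\pi s)\,\hat R(s)=\widehat{\nabla R}(s)-B(s).$$
The entire function $B$ comes from the vertical segments at $\xi_0$, and
$$|B(s)|\le C\sup|R|\,\frac{e^{-\xi_0\operatorname{Re}s+2\pi|\operatorname{Im}s|}}{1+|\operatorname{Im}s|}.$$
So $\hat R$ continues to $\operatorname{Re}s<\alpha$, with at most double poles at the integers $j\ge0$. Their principal parts define $a_j,b_j$. The claims follow from the Paley–Wiener and Plancherel theorems. ∎

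**Proposition 4.2.** *For generic $\hbar$ we have $\Xi=E(\xi)\,\Theta$, with $E$ independent of $\kappa$.*

*Proof.* Denote the given generic value by $\hbar_0$. Choose $K$ so large that $\Theta$ converges at $\hbar_0$ for $|\kappa|\ge K$ and $|m|\le1$. Take $\kappa',\kappa''\in i[K,K+1]$, and let $\kappa$ range over $\{\pm\kappa',\pm\kappa''\}$. We proceed in four steps.

**Step 1.** For every $\hbar$ in a thin complex neighbourhood of the positive axis,
$$\Xi(\kappa,\xi)\,e^{J_0(i\pi/2,\xi)-J_0(\delta_0,\xi)}\longrightarrow1\qquad(\operatorname{Re}\xi\to-\infty).\tag{4.1}$$
The convergence is uniform for $|\operatorname{Im}\xi|\le2\pi+\varepsilon$ and locally uniform in $\hbar$.

Indeed, by Proposition 1.4 and (2.5), the translates in $\xi$ of the left-hand side form a normal family in $(\xi,\hbar)$. By (3.1), they tend to 1 for real $\xi$ and small real $\hbar$. Vitali's theorem gives (4.1).

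**Step 2.** Fix $\alpha_*>0$. Let $\Theta_N$ be obtained from $\Theta$ by keeping the terms with $|n|\le N$ and replacing $\delta,J_1,J_2$ by their truncations.

Choose a small $\hbar_1$ such that Proposition 3.1 applies near $\hbar_1$, with $K+1$ in place of $K$. The function $\Theta_N$ is holomorphic in $\hbar$ on a thin complex neighbourhood of $[\hbar_1,\hbar_0]$, apart from finitely many poles at rational $\hbar/2\pi$. Removing these poles leaves a connected domain $\Omega$.

For real $\hbar$ and $\xi$, the $n$th term of $\Theta_N$ is $O(\tilde m^{n^2-|n|/2})$ relative to the term $n=0$. Thus $\Theta_N\sim e^{J_0(\delta_0,\xi)}$ as $\operatorname{Re}\xi\to-\infty$. For real $\xi$ and $\hbar\in\Omega$,
$$\tau_\kappa:=\tilde m^{1/2}\,\Theta_N(-\kappa,\xi)^2/\Theta_N(\kappa,\xi)^2=O(e^{\gamma\xi}),\qquad\gamma=\pi/2\hbar_0 .$$
The proof of Proposition 2.3 matches terms order by order. Hence $\Theta_N$ satisfies (2.6) with relative error $O(e^{\alpha_*\xi})$, provided $N>\alpha_*$ is large enough. The required $N$ depends only on $\alpha_*$ and $\hbar_0$. We choose $N$ first, and then $\hbar_1$ and $\Omega$.

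**Step 3.** Set $R_\kappa=\log(\Xi/\Theta_N)$, and let $R$ be the vector of all differences of the four functions $R_\kappa$. By (4.1), $R\to0$ in the half-strip as $\operatorname{Re}\xi\to-\infty$. Comparing (1.3) with (2.6), we get for real $\xi$
$$\nabla R_\kappa+\log(1+\tilde m^{1/2})=\log\frac{1+\tau_\kappa e^{2(R_{-\kappa}-R_\kappa)}}{1+\tau_\kappa}+O(e^{\alpha_*\xi}).$$
Therefore
$$|\nabla R|\le Ce^{\gamma\xi}|R|+O(e^{\alpha_*\xi}).\tag{4.2}$$

Suppose that $\|R\|_\alpha$ is locally bounded on $\Omega$; this is true for $\alpha<0$. By (4.2), Lemma 4.1 applies with any non-integer exponent $\alpha'<\min(\alpha+\gamma,\alpha_*)$.

The resulting coefficients $a_j,b_j$ are holomorphic on $\Omega$. For real $\hbar$ near $\hbar_1$ they vanish by (3.2), since there $\tilde m^{1/2}=O(m^N)$ if $\hbar_1$ is small enough. Hence they vanish identically, and $\|R\|_{\alpha'}$ is locally bounded.

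After finitely many repetitions we obtain $\|R\|_\alpha<\infty$ for all $\alpha<\alpha_*$.

**Step 4.** Now set $\hbar=\hbar_0$ and define $R$ with $\Theta$ in place of $\Theta_N$. By Proposition 2.2, $\Theta/\Theta_N-1$ is smaller than any prescribed power of $m$ when $N$ is large. Since $\alpha_*$ was arbitrary, $\|R\|_\alpha<\infty$ for all $\alpha$.

Moreover, (4.2) now holds with no error term. For $\alpha\in\mathbb N+\frac12$, Lemma 4.1 gives
$$\|R\|_\alpha\le Ce^{\gamma\xi_0}\|R\|_\alpha+Ce^{-\alpha\xi_0},$$
with $C$ independent of $\alpha$ and $\xi_0$. Take $\xi_0$ so negative that $Ce^{\gamma\xi_0}\le\frac12$. Then $\int_{-\infty}^{\xi_0}|R|^2e^{2\alpha(\xi_0-\xi)}d\xi$ stays bounded as $\alpha\to\infty$. Hence $R=0$.

Thus $\Xi(\kappa',\xi)\Theta(\kappa'',\xi)=\Xi(\kappa'',\xi)\Theta(\kappa',\xi)$. This identity continues analytically to all $\xi$ with $|\operatorname{Im}\xi|<2\pi+\hbar$ and all large $\kappa',\kappa''$. ∎

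**Proposition 4.3.** *We have $E=e^A$, with $A$ given by (0.3).*

*Proof.* Let $\kappa\to\infty$ with $\arg\kappa=\operatorname{Im}\xi/4$. By (2.2), $\Theta\sim e^{J_{\rm pol}(\log\kappa,\xi)}$. Since also $\Xi(0,\xi)=1$, the function $E$ is holomorphic and zero-free in the strip.

The function $\log E$ has three properties:

1. By (4.1), $\log E(\xi)+J_0(i\pi/2,\xi)\to0$ as $\operatorname{Re}\xi\to-\infty$.
2. By (1.3) and (2.6), $\nabla\log E=-\log(1+\tilde m^{1/2})$.
3. By (1.2) and the asymptotics just found,
$$\log E(\xi)-\log E(-\xi)=\frac{\xi^3}{24\pi\hbar}-\frac\xi2\Big(\frac\pi{3\hbar}-\frac\hbar{12\pi}\Big).\tag{4.3}$$

The function $A$ has the same properties. The first follows from (2.5) by raising the contour in the term containing $e^{-iu\xi}$. The second follows from
$$\frac12\int_{\mathbb R+i0}\frac{e^{-iu\xi}\,du}{u\sinh\hbar u}=-\log(1+\tilde m^{1/2}).$$
The third follows from the residue at $u=0$.

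So $H=\log E-A$ is even, satisfies $\nabla H=0$, and tends to zero at both ends of the strip $|\operatorname{Im}\xi|\le2\pi$. The function $H(\xi+2\pi i)-H(\xi)$ is $2\pi i$-periodic, so it vanishes by Liouville's theorem. Then $H$ itself is periodic and vanishes for the same reason. ∎

Both sides of (0.2) are continuous in $\hbar$, and generic values are dense. We have therefore proved the following.

**Theorem 4.4.** *Let $\hbar>0$ and $|\operatorname{Im}\xi|<2\pi+\hbar$. There is a constant $K(\hbar)$ such that for $|\kappa|\ge K(\hbar)(1+|m|^{1/2})$,*
$$\det(1+\kappa O_\xi^{-1})=e^{A(\xi)}\sum_{n\in\mathbb Z}e^{J(\delta(\kappa)+2\pi in,\ \xi)},$$
*where $J$ and $A$ are given by (0.1) and (0.3). For non-generic $\hbar$, the function $J$ is understood as in Proposition 2.2. For non-real $\xi$, the left-hand side is understood by analytic continuation.*

**Remark 4.5.** In particular, the right-hand side extends to an entire function of $\kappa$. For real $\xi$, its zeros are the negatives of the eigenvalues of $O_\xi$. This is the exact quantization condition of [GHM1].

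**Remark 4.6.** The conjecture of [GHM1] is stated for other toric Calabi–Yau threefolds as well. We make no claim about those.

## 5. The ABJM matrix model

In the form given in [MP], the ABJM partition function at level $k$ is
$$Z_k(N)=\frac1{N!}\int_{\mathbb R^N}\det\Big[\frac1{\cosh\frac{y_i-y_j}{2k}}\Big]\prod_{j=1}^N\frac{dy_j}{8\pi k\cosh(y_j/2)} .$$
Take $\hbar=\pi k$ and $\xi=i\hbar$. Since $\omega(y+i\hbar/2)\,\omega(y-i\hbar/2)=1/c(y)$, we have
$$\sum_NZ_k(N)e^{N\mu}=\Xi(e^{\mu+i\hbar/4},i\hbar).$$
The next statement is the Airy formula predicted in [FHM], [MP].

**Corollary 5.1.** *Let $k>0$, $C=2/(\pi^2k)$, $B=k/24+1/(3k)$ and $A_k=\operatorname{Re}A(i\hbar)$. There is $c>0$ such that, as $N\to\infty$,*
$$Z_k(N)=e^{A_k}\,C^{-1/3}\operatorname{Ai}\big(C^{-1/3}(N-B)\big)\,\big(1+O(e^{-c\sqrt N})\big).$$

*Proof.* Apply Cauchy's formula on the circle $\operatorname{Re}\mu=\mu_*=\sqrt{(N-B)/C}$. By Theorem 4.4, the sum over $n$ unfolds the circle into a vertical line:
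$$Z_k(N)=\frac1{2\pi i}\int_{\mu_*-i\infty}^{\mu_*+i\infty}e^{A+J-N\mu}\,d\mu .$$
By (4.3), $\operatorname{Im}A(i\hbar)=-\pi/12$. A direct substitution then gives
$$A(i\hbar)+J_{\rm pol}(\mu+i\hbar/4,i\hbar)=\tfrac C3\mu^3+B\mu+A_k .$$
This polynomial produces the Airy function.

By (2.2) and $\delta=\log\kappa+O(\kappa^{-2})$, the rest of the exponent is $O((1+|\mu|^2)e^{-c\mu_*})$. The modulus of the main integrand is its value at $\mu_*$ times $e^{-C\mu_*(\operatorname{Im}\mu)^2}$. This gives the stated error. ∎

## References

[Ar] N. Arbesfeld, *K-theoretic Donaldson–Thomas theory and the Hilbert scheme of points on a surface*, Algebr. Geom. 8 (2021).

[B] A. Borodin, *Point processes and the infinite symmetric group. Part IV: Matrix Whittaker kernel*, arXiv preprint (1998).

[BGT1] G. Bonelli, A. Grassi, A. Tanzini, *Seiberg–Witten theory as a Fermi gas*, Lett. Math. Phys. 107 (2017).

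[BGT2] G. Bonelli, A. Grassi, A. Tanzini, *Quantum curves and q-deformed Painlevé equations*, Lett. Math. Phys. 109 (2019).

[BS] M. Bershtein, A. Shchechkin, *Painlevé equations from Nakajima–Yoshioka blowup relations*, Lett. Math. Phys. 109 (2019).

[BSV] B. Basso, A. Sever, P. Vieira, *Hexagonal Wilson loops in planar N=4 SYM theory at finite coupling*, J. Phys. A 49 (2016).

[DKS] C. Doran, M. Kerr, S. Sinha Babu, *K₂ and quantum curves*, Adv. Theor. Math. Phys. 27 (2023).

[FHM] H. Fuji, S. Hirano, S. Moriyama, *Summing up all genus free energy of ABJM matrix model*, JHEP (2011).

[FM] G. Felder, M. Müller-Lennert, *Analyticity of Nekrasov partition functions*, Comm. Math. Phys. 364 (2018).

[FT] L. Faddeev, L. Takhtajan, *The spectral theory of a functional-difference operator in conformal field theory*, Izv. Math. 79 (2015).

[GG] A. Grassi, J. Gu, *BPS relations from spectral problems and blowup equations*, Lett. Math. Phys. 109 (2019).

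[GGH] P. Gavrylenko, A. Grassi, Q. Hao, *Connecting topological strings and spectral theory via non-autonomous Toda equations*, arXiv preprint (2023).

[GHM1] A. Grassi, Y. Hatsuda, M. Mariño, *Topological strings from quantum mechanics*, Ann. Henri Poincaré 17 (2016).

[GHM2] A. Grassi, Y. Hatsuda, M. Mariño, *Quantization conditions and functional equations in ABJ(M) theories*, J. Phys. A 49 (2016).

[HMMO] Y. Hatsuda, M. Mariño, S. Moriyama, K. Okuyama, *Non-perturbative effects and the refined topological string*, JHEP (2014).

[IKV] A. Iqbal, C. Kozçaz, C. Vafa, *The refined topological vertex*, JHEP (2009).

[KMZ] R. Kashaev, M. Mariño, S. Zakany, *Matrix models from operators and topological strings, 2*, Ann. Henri Poincaré 17 (2016).

[KNP] N. Kubo, T. Nosaka, Y. Pang, *Exact large N expansion of N=4 U(N)×U(N+M) ABJM theory from bilinear relations*, arXiv preprint (2024).

[Ko] Y. Konishi, *Integrality of Gopakumar–Vafa invariants of toric Calabi–Yau threefolds*, Publ. RIMS 42 (2006).

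[KT] K. Kozlowski, J. Teschner, *TBA for the Toda chain*, in New Trends in Quantum Integrable Systems, World Scientific, 2011.

[LST] A. Laptev, L. Schimmer, L. Takhtajan, *Weyl type asymptotics and bounds for the eigenvalues of functional-difference operators for mirror curves*, Geom. Funct. Anal. 26 (2016).

[MN] Y. Matsuhira, H. Nagoya, *Combinatorial expressions for the tau functions of q-Painlevé V and III equations*, SIGMA 15 (2019).

[MP] M. Mariño, P. Putrov, *ABJM theory as a Fermi gas*, J. Stat. Mech. (2012).

[MY] C. Meneghelli, G. Yang, *Mayer-cluster expansion of instanton partition functions and thermodynamic Bethe ansatz*, JHEP (2014).

[NO] N. Nekrasov, A. Okounkov, *Membranes and sheaves*, Algebr. Geom. 3 (2016).

[NS] N. Nekrasov, S. Shatashvili, *Quantization of integrable systems and four dimensional gauge theories*, in XVIth International Congress on Mathematical Physics, World Scientific, 2010.

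[NY] H. Nakajima, K. Yoshioka, *Instanton counting on blowup. II. K-theoretic partition function*, Transform. Groups 10 (2005).

[Pe] P. Peng, *A simple proof of Gopakumar–Vafa conjecture for local toric Calabi–Yau manifolds*, Comm. Math. Phys. 276 (2007).
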